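\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{lmodern}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ud}{\,{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Lipschitz regularity and the Eells--Sampson inequality \\ for harmonic map heat flows on RCD spaces \\ via elliptic regularisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
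\maketitle

\begin{abstract}
\noindent We prove that every weak solution of the harmonic map heat flow from an $\RCD(K,N)$ space into a $\CAT(0)$ space is locally Lipschitz in space and time, and that its energy density satisfies the Eells--Sampson inequality with the sharp constant $K$. Lipschitz regularity of the flow was previously known for smooth domains. The inequality appears to be new even for harmonic maps, for which it was known on these spaces with the pointwise Lipschitz constant in place of the energy density. The proof approximates the flow by minimisers of De Giorgi's exponentially weighted functional, and discretises the resulting convex problem by barycentres of the heat kernel. As an application, we extend the Eells--Sampson convergence theorem to compact $\RCD(K,N)$ domains and compact locally $\CAT(0)$ targets.
\end{abstract}

\section{Introduction}
Harmonic maps into spaces of nonpositive curvature are a standard tool in geometry and rigidity theory, and the heat flow is the classical way to produce them. Let $u$ solve the flow between Riemannian manifolds, with Ricci curvature at least $K$ on the domain and nonpositive sectional curvature on the target. The Bochner formula of Eells and Sampson \cite{ES} then gives
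\begin{equation}\label{eq:ES}
 \tfrac12(\Delta-\partial_t)|\nabla u|^2\ \ge\ \big|\nabla|\nabla u|\big|^2+K|\nabla u|^2,
\end{equation}
where $|\nabla u|^2$ is the energy density. Gradient bounds, long-time existence and convergence to a harmonic map all rest on this inequality.

Both curvature hypotheses make sense without smoothness. We take as domain an $\RCD(K,N)$ space $(X,\dist,\m)$ with $N<\infty$. This class contains Ricci limit spaces and finite-dimensional Alexandrov spaces. We take as target a complete $\CAT(0)$ space $(Y,\rho)$, not necessarily locally compact. The heat flow is then the $L^2$ gradient flow of the Korevaar--Schoen energy
\[
 E(u)=\frac12\int_\Omega|\nabla u|^2\ud\m,\qquad \Omega\subset X\text{ open}.
\]
It exists and is unique by the theory of Mayer \cite{Mayer} and Jost \cite{Jost98}; see \cite{GT,GN} for $\RCD$ domains. This construction gives maps of finite energy, but no pointwise regularity.

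The stationary problem has a long history. For Riemannian domains, Lipschitz regularity is due to Gromov and Schoen \cite{GS} and Korevaar and Schoen \cite{KS}, and a Bochner inequality for the energy density to Freidin \cite{Freidin}. Zhang and Zhu \cite{ZZ18} proved Lipschitz regularity on Alexandrov domains. Gigli \cite{Gig23} and Mondino and Semola \cite{MS} extended it to $\RCD(K,N)$ domains. The Bochner inequalities in \cite{Gig23,MS} concern the pointwise Lipschitz constant, that is, the operator norm of the differential. The energy density is instead the squared Hilbert--Schmidt norm.

The regularity of the flow was understood much more recently. Lin, Segatti, Sire and Wang \cite{LSSW} used elliptic regularisation to prove spatial Lipschitz regularity for a wide class of $\CAT(0)$ targets. Zhang and Zhu \cite{ZZ26} obtained Lipschitz regularity in space and time for all $\CAT(0)$ targets, together with a Bochner-type inequality, and Lin and Wang \cite{LW} gave an elementary proof of the regularity. In these works the domain is a smooth Riemannian manifold.

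To the best of our knowledge, two questions have therefore remained open on $\RCD(K,N)$ domains. Is the heat flow Lipschitz? Does the energy density satisfy \eqref{eq:ES}, even for harmonic maps? In this work we answer both affirmatively, for all local weak solutions and with no further assumption on $X$ or $Y$; see Theorem \ref{thm:main}. We do not use the elliptic regularity results above, so we also obtain a new proof of Lipschitz continuity for harmonic maps.

The strategy is taken from the work of Banjai, Georgoulis and Hennessy \cite{BGH} on semilinear wave equations. They replace the evolution by De Giorgi's convex, exponentially weighted minimisation problem in space-time, and discretise that problem, whose ellipticity makes the discrete problem well-posed without any step restriction. In our setting the weighted functional is the Dirichlet energy of a map defined on a weighted cylinder over $X$. The cylinder is again an $\RCD$ space, and the weight gives it a spectral gap.

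In place of finite elements, we discretise by taking barycentres with respect to the heat kernel. Such mean value schemes go back to Jost \cite{Jost94} and Sturm \cite{Sturm05}, who also observed that they propagate Lipschitz bounds under a curvature condition. The difficulty is to show that the scheme converges to the Korevaar--Schoen minimiser. We do this through a reverse Poincar\'e inequality for barycentres with the sharp constant. The energy density is then controlled by means of Braun's estimate \cite{Braun} for the heat flow on $1$-forms.

The paper is organised as follows. Section \ref{sec:reg} introduces the weighted functional and bounds the distance from its minimiser to a given weak solution. Section \ref{sec:disc} defines the discretisation and proves its convergence. Section \ref{sec:apriori} contains the Bochner inequality for the minimiser and the main theorem. Applications are given in Section \ref{sec:appl} and conclusions in Section \ref{sec:concl}. A short-time heat kernel computation is deferred to Appendix \ref{app}.

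\section{Elliptic regularisation for the harmonic map heat flow}\label{sec:reg}
De Giorgi \cite{DG} proposed to recover solutions of nonlinear wave equations from minimisers of convex functionals carrying the weight $e^{-t/\varepsilon}$; see \cite{Stef,ST} for the proofs of convergence. For first-order flows the corresponding method appears in \cite{Ilm}, and in metric spaces in \cite{RSSS,LSSW}. The functional for our problem is
\begin{equation}\label{eq:functional}
 \mathcal I_\varepsilon(V)=\frac12\int_0^Te^{-\frac t\varepsilon}\int_O\Big(\varepsilon|\partial_tV|^2+|\nabla V|^2\Big)\ud\m\ud t,\qquad O\Subset\Omega .
\end{equation}
As in \cite{Ilm}, rescaling time turns it into an isotropic energy in one more dimension. This lets us treat the flow by comparison arguments that apply to minimisers.

\subsection{Notation and weak solutions}
Throughout, $1<N<\infty$, the measure $\m$ has full support, and $X$ is not a point. We fix $o\in Y$ and write $K^-=\max\{-K,0\}$. We first list the published facts that we use. In them $M$ is any $\RCD(K,N)$ space, and $C$ depends only on $N$ and $K^-R^2$.

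\begin{itemize}
\item[(R1)] \emph{Calculus} \cite{AGS14,Gig18,MN,BS}. There is an integer $n$ such that almost every point has the unique tangent cone $\R^n$, and the tangent module has a measurable orthonormal frame $e_1,\dots,e_n$. The differential $d$ is local and closed. Sobolev functions with locally bounded gradient are locally Lipschitz, with constants controlled by the bound. For $r\le R$ there is a cut-off $0\le\eta\le1$, compactly supported in $B_{2r}$ and equal to $1$ on $B_{3r/2}$, with $r|d\eta|+r^2|\Delta\eta|\le C$. Similar cut-offs exist for any compact subset of an open set.

\item[(R2)] \emph{Heat flow} \cite{JLZ,AGS15}. The semigroup $P_s=e^{s\Delta}$ has a positive symmetric kernel $p_s$, and $P_s1=1$. For $s\le R^2$ and $f\in L^2$,
\begin{gather}
 p_s(x,y)+\sqrt s\,|d_yp_s(x,y)|\le \frac{C}{\m(B_{\sqrt s}(x))}\,e^{-\dist^2(x,y)/5s},\label{eq:gauss}\\
 2c(s)\,|dP_sf|^2\le P_s(f^2)-(P_sf)^2,\qquad c(s):=\int_0^se^{2K\tau}\ud\tau .\label{eq:revP}
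\end{gather}

\item[(R3)] \emph{Heat flow on $1$-forms} \cite{Gig18,Braun}. There is a semigroup $H_s$ on $1$-forms with $dP_sf=H_sdf$ for $f\in W^{1,2}$, and $|H_s\omega|\le e^{-Ks}P_s|\omega|$. Consequently $H_s$ has a kernel. That is, in the frame of (R1) there are measurable $n\times n$ matrices $L_s(x,y)$ such that
\begin{equation}\label{eq:kernel}
 (dP_sf)_x(v)=\int_M df_y\big(L_s(x,y)v\big)\,p_s(x,y)\ud\m(y),\qquad \|L_s(x,y)\|_{\rm op}\le e^{-Ks}.
\end{equation}

\item[(R4)] \emph{Products} \cite{AGS14,EKS,GR}. For $\lambda\ge0$, the product of $X$ with $(\R,e^{-\lambda z}{\rm d}z)$ is an $\RCD(\min\{K,-\lambda^2\},N+2)$ space with frame $e_1,\dots,e_n,\partial_z$. Its heat semigroup is the tensor product of those of the factors. An $L^2$ function on it is Sobolev if and only if almost all its slices are Sobolev with square integrable differentials, and these are the components of its differential.
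\end{itemize}

Let $L^2(M;Y)$ be the space of essentially separably valued Borel maps $u$ with $\rho(u,o)\in L^2$. It is a complete $\CAT(0)$ space with distance $D(u,v)=\|\rho(u,v)\|_{L^2}$. Let $\mathcal L$ be the set of $1$-Lipschitz functions on $Y$ vanishing at $o$. A map $u\in L^2(M;Y)$ belongs to $W^{1,2}(M;Y)$ if the functions $\varphi\circ u$, $\varphi\in\mathcal L$, are Sobolev and their gradients have a common bound in $L^2$. For a vector field $v$ we set
\[
 |du(v)|:=\esssup_{\varphi\in\mathcal L}|d(\varphi\circ u)(v)| .
\]
Local spaces are defined in the usual way. We write $[p,q]_\theta$ for the point at fraction $\theta$ along the geodesic from $p$ to $q$.

\begin{itemize}
\item[(M1)] \emph{Energy density} \cite{GT}. Almost everywhere, $v\mapsto|du(v)|^2$ is a quadratic form; we denote its trace by $|du|^2$. Put
\[
 k_r[u](x):=\frac{1}{r^2\,\m(B_r(x))}\int_{B_r(x)}\rho^2(u(x),u(y))\ud\m(y).
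\]
A map $u\in L^2(M;Y)$ is Sobolev if and only if $k_r[u]$ stays bounded in $L^1$ as $r\to0$. In that case $(n+2)k_r[u]\to|du|^2$ almost everywhere and in $L^1$.

\item[(M2)] \emph{Comparison} \cite{KS,Sturm03}. In a $\CAT(0)$ space,
\begin{align}
 \rho^2(y,[p,q]_\theta)&\le(1-\theta)\rho^2(y,p)+\theta\rho^2(y,q)-\theta(1-\theta)\rho^2(p,q),\label{eq:cat1}\\
 \rho^2([p,q]_\theta,[p',q']_\theta)&\le(1-\theta)\rho^2(p,p')+\theta\rho^2(q,q')-\theta(1-\theta)\big(\rho(p,q)-\rho(p',q')\big)^2.\label{eq:cat2}
\end{align}
In any quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides.

\item[(M3)] \emph{Barycentres} \cite{Sturm03}. The barycentre map is $1$-Lipschitz for the Wasserstein distance $W_1$. If $\nu$ has finite second moment and $b=\bary\nu$, then
\begin{equation}\label{eq:var}
 \int\rho^2(b,\cdot)\ud\nu+\rho^2(b,q)\le\int\rho^2(q,\cdot)\ud\nu\qquad\text{for all }q\in Y.
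\end{equation}
\end{itemize}
By (M1) and \eqref{eq:cat2}, $[u,v]_\theta$ is Sobolev whenever $u,v$ are Sobolev and $\theta:M\to[0,1]$ is Lipschitz. For constant $\theta$,
\begin{equation}\label{eq:convex}
 |d[u,v]_\theta|^2+\theta(1-\theta)\,|d\rho(u,v)|^2\le(1-\theta)|du|^2+\theta|dv|^2 .
\end{equation}
We also need two elementary lemmas.

\begin{lemma}[Composition]\label{lem:comp}
Let $(S,\rho_S)$ be a separable metric space, and let $\gamma_j:S\to\R$ satisfy $\rho_S(a,a')=\sup_{j\in\mathbb N}|\gamma_j(a)-\gamma_j(a')|$. Let $\nu:M\to S$ be locally square integrable. Suppose that $\gamma_j\circ\nu\in W^{1,2}_\loc$ and $|d(\gamma_j\circ\nu)(e_i)|\le G_i\in L^2$ for all $i,j$. Then $\psi\circ\nu\in W^{1,2}_\loc$ and $|d(\psi\circ\nu)(e_i)|\le G_i$ for every $1$-Lipschitz $\psi:S\to\R$.
\end{lemma}
\begin{proof}
For a dense sequence $(a_k)$ we have $\psi=\inf_k\big(\psi(a_k)+\sup_j|\gamma_j-\gamma_j(a_k)|\big)$. By locality, the bounds are preserved under finite maxima and minima. By closedness of $d$, they are preserved under limits in $L^2_\loc$.
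\end{proof}

\begin{lemma}[Lower semicontinuity]\label{lem:lsc}
Let $u_k\to u$ in $L^2(M;Y)$, with $\int|du_k|^2$ bounded. Then $u\in W^{1,2}(M;Y)$ and $\int|du|^2\le\liminf\int|du_k|^2$. If moreover $\limsup\int|du_k|^2\le\int|du|^2$, then $|du_k(e_i)|\to|du(e_i)|$ in $L^2$ for each $i$.
\end{lemma}
\begin{proof}
Along a subsequence, $|du_k(e_i)|\rightharpoonup G_i$ in $L^2$. Since $d(\varphi\circ u_k)\rightharpoonup d(\varphi\circ u)$ for $\varphi\in\mathcal L$, we get $|du(e_i)|\le G_i$, which gives the first claim. Under the extra assumption, $G_i=|du(e_i)|$ and the norms converge, so the convergence is strong.
\end{proof}

For maps on $X$ we write $|\nabla u|=|du|$. For maps on $X\times\R$ we write
\[
 |\nabla u|^2=\sum_{i=1}^n|du(e_i)|^2,\qquad|\partial_tu|=|du(\partial_t)| .
\]
By Lemma \ref{lem:comp}, $|du(e_i)|$ can be computed from countably many distance functions. Hence (R4) extends to maps: $|\nabla u|^2(\cdot,t)$ is the energy density of $u(t)$, and $|\partial_tu|(x,\cdot)$ is the metric derivative of $u(x,\cdot)$. By Minkowski's inequality and Fatou's lemma, $t\mapsto u(t)$ is then absolutely continuous in $L^2(O;Y)$, with metric speed $|u'|=\||\partial_tu|\|_{L^2(O)}$.

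\begin{definition}\label{def:weak}
Let $\Omega\subset X$ be open and let $I$ be an open interval. A map $u\in W^{1,2}_\loc(\Omega\times I;Y)$ is a \emph{weak solution} if, for every open $O\Subset\Omega$ and almost every $t\in I$,
\begin{equation}\label{eq:EVI}
 \limsup_{h\downarrow0}\frac1{2h}\int_O\Big(\rho^2(u(t+h),w)-\rho^2(u(t),w)\Big)\ud\m\le\frac12\int_O\Big(|\nabla w|^2-|\nabla u(t)|^2\Big)\ud\m
\end{equation}
for all $w\in W^{1,2}_\loc(\Omega;Y)$ with $w=u(t)$ almost everywhere outside $O$.
\end{definition}

\begin{remark}\label{rem:examples}
Locally energy minimising maps are time-independent weak solutions. The semigroup solutions of \cite{Mayer,Jost98,GN}, with or without Dirichlet data, are weak solutions on $\Omega\times(0,\infty)$. Indeed, they are locally Lipschitz curves in $L^2(\Omega;Y)$ with locally bounded energy, so they are Sobolev in space-time by (R4) and difference quotients. They satisfy \eqref{eq:EVI} with $\Omega$ in place of $O$ at every $t>0$ \cite[Theorem 4.0.4]{AGS08}. Outside $O$, the integrand on the left is nonnegative and the one on the right vanishes.
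\end{remark}

\subsection{Minimisation for the continuous problem}
Fix a weak solution $u$, an open set $O\Subset\Omega$, and a compact subinterval of $I$, which we translate to $[0,T]$. Set $Q=O\times(0,T)$. Let $\bar u=[o,u]_\chi$, where $\chi$ is a Lipschitz cut-off with compact support in $\Omega\times I$ and equal to $1$ near $\overline Q$. We minimise \eqref{eq:functional} over
\[
 \mathcal K=\{V\in W^{1,2}(X\times\R;Y):\ V=\bar u\text{ a.e. outside }Q\}.
\]
Put $\lambda=\varepsilon^{-1/2}$ and $z=\lambda t$. Let $Z$ be the space $X\times\R_z$ with the product distance and the measure $\m_Z=\m\otimes e^{-\lambda z}{\rm d}z$. We regard $Q$ as a subset of $Z$, and functions of $(x,t)$ as functions on $Z$. Then
\[
 \int_Q|dV|^2\ud\m_Z=2\lambda\,\mathcal I_\varepsilon(V).
\]
By locality, our problem is to minimise $\int_Z|dV|^2\ud\m_Z$ over $\mathcal K$. The substitution $f=e^{\lambda z/2}h$ shows that the weight produces a spectral gap:
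\begin{equation}\label{eq:gap}
 \frac{\lambda^2}{4}\int_Zf^2\ud\m_Z\le\int_Z|\partial_zf|^2\ud\m_Z\qquad\text{for all }f\in W^{1,2}(Z).
\end{equation}

\begin{theorem}[Well-posedness and stability]\label{thm:min}
The functional $\mathcal I_\varepsilon$ has a unique minimiser $U=U^\varepsilon$ in $\mathcal K$. If $V_k\in W^{1,2}(Z;Y)$ satisfy
\begin{equation}\label{eq:adm}
 \int_{Z\setminus Q}\rho^2(V_k,\bar u)\ud\m_Z\to0
\end{equation}
and $\limsup\int_Z|dV_k|^2\ud\m_Z\le\int_Z|dU|^2\ud\m_Z$, then $V_k\to U$ in $L^2(Z;Y)$.
\end{theorem}
\begin{proof}
Let $\mu$ be the infimum of $\liminf\int_Z|dV_k|^2\ud\m_Z$ over all sequences satisfying \eqref{eq:adm}. Call such a sequence optimal if its energies converge to $\mu$. Optimal sequences exist by a diagonal argument.

If $(V_k)$ and $(V_k')$ are optimal, then their midpoints satisfy \eqref{eq:adm}. So \eqref{eq:convex} gives $\int_Z|d\rho(V_k,V_k')|^2\ud\m_Z\to0$, and \eqref{eq:gap} gives $D(V_k,V_k')\to0$. Applying this also to subsequences, we find that all optimal sequences are Cauchy and have the same limit $U$.

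By Lemma \ref{lem:lsc}, $U\in\mathcal K$ and its energy is at most $\mu$. Constant sequences show that every element of $\mathcal K$ has energy at least $\mu$. Thus $U$ is a minimiser with energy $\mu$, and the remaining claims follow.
\end{proof}

\subsection{Regularisation error}
Since $u$ and $U$ have the same boundary values, each can be tested against the other. In this subsection $D$ is the distance of $L^2(O;Y)$, $E(w)=\frac12\int_O|\nabla w|^2\ud\m$, and $\|u'\|^2=\int_0^T|u'|^2\ud t$.

\begin{theorem}[Error bound]\label{thm:error}
For $\varepsilon\le T/2$ we have $\|U'\|\le\|u'\|$ and
\[
 \int_0^TD^2(U,u)\ud t\le33\,\varepsilon T\|u'\|^2,\qquad\int_0^TE(U)\ud t\le\int_0^TE(u)\ud t+7\sqrt{\varepsilon T}\,\|u'\|^2 .
\]
Consequently, $|\nabla U^\varepsilon|\to|\nabla u|$ and $|\partial_tU^\varepsilon|\to|\partial_tu|$ in $L^2(Q,\m\otimes{\rm d}t)$ as $\varepsilon\to0$.
\end{theorem}
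\begin{proof}
Let $\delta(t)=D(U(t),u(t))$, which vanishes at $t=0$ and $t=T$, and let
\[
 b(t)=\limsup_{h\downarrow0}\frac{D^2(U(t),u(t+h))-\delta^2(t)}{2h}.
\]
The triangle inequality and \eqref{eq:EVI} with $w=U(t)$ give, for almost every $t$,
\begin{equation}\label{eq:b}
 |b|\le\delta|u'|,\qquad b\le E(U)-E(u).
\end{equation}

Let $\theta:[0,T]\to[0,1)$ be smooth and nondecreasing. The map $W(t)=[U(t),u(t)]_{\theta(t)}$, extended by $\bar u$, belongs to $\mathcal K$. We claim that, almost everywhere,
\begin{equation}\label{eq:speed}
 |W'|^2\le(1-\theta)|U'|^2+\theta|u'|^2+\theta'\big(2b-(1-\theta)(\delta^2)'\big)+(\theta')^2\delta^2 .
\end{equation}
Denote values at time $t+h$ by a subscript $+$. Put $\widetilde W=[U_+,u_+]_\theta$ and $\beta=(\theta_+-\theta)/(1-\theta)$, so that $W_+=[\widetilde W,u_+]_\beta$. By \eqref{eq:cat1} and \eqref{eq:cat2},
\begin{align*}
 D^2(W,W_+)&\le(1-\beta)D^2(W,\widetilde W)+\beta D^2(W,u_+)-\beta(1-\beta)(1-\theta)^2\delta_+^2,\\
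 D^2(W,\widetilde W)&\le(1-\theta)D^2(U,U_+)+\theta D^2(u,u_+),\\
 D^2(W,u_+)&\le(1-\theta)D^2(U,u_+)+\theta D^2(u,u_+)-\theta(1-\theta)\delta^2\\
 &\le(1-\theta)^2\delta^2+2h(1-\theta)b+o(h).
\end{align*}
Insert the last two bounds into the first, divide by $h^2$, and use $\beta/h\to\theta'/(1-\theta)$. This proves \eqref{eq:speed}.

By \eqref{eq:convex}, we also have $E(W)\le(1-\theta)E(U)+\theta E(u)$. Choose $\theta=\sigma e^{t/\varepsilon}\psi$, where $\psi>0$, $\psi+\varepsilon\psi'\ge0$ and $\sigma>0$ is small. Dividing $\mathcal I_\varepsilon(W)-\mathcal I_\varepsilon(U)\ge0$ by $\sigma$ and letting $\sigma\to0$, we obtain
\begin{equation}\label{eq:master}
 0\le\int_0^T\Big(\frac\varepsilon2\psi\big(|u'|^2-|U'|^2\big)+(\psi+\varepsilon\psi')\big(b-\tfrac12(\delta^2)'\big)-\psi\big(E(U)-E(u)\big)\Big)\ud t .
\end{equation}
For $\psi=1$, this reads
\begin{equation}\label{eq:psi1}
 \frac\varepsilon2\|U'\|^2+\int_0^T\big(E(U)-E(u)-b\big)\ud t\le\frac\varepsilon2\|u'\|^2 ,
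\end{equation}
and \eqref{eq:b} gives $\|U'\|\le\|u'\|$. For $\psi=e^{-t/T}$, we integrate by parts in \eqref{eq:master} and use \eqref{eq:b}, to get
\[
 \frac1{4T}\int_0^T\psi\delta^2\ud t\le\int_0^T\psi\Big(\frac\varepsilon2|u'|^2+\frac\varepsilon T\delta|u'|\Big)\ud t\le\int_0^T\psi\Big(\frac{3\varepsilon}2|u'|^2+\frac{\delta^2}{8T}\Big)\ud t .
\]
This gives the bound for $\delta$, since $12e<33$. The energy bound follows from \eqref{eq:psi1} and $|b|\le\delta|u'|$. The last assertion is Lemma \ref{lem:lsc}, applied on the unweighted product $X\times\R$.
\end{proof}

\section{Barycentric discretisation}\label{sec:disc}
In this section $\varepsilon$ is fixed, and integrals are over $Z$ with respect to $\m_Z$. Let $\PP_s$ be the heat semigroup of $Z$ and $\pp_s$ its kernel. Its generator is $\Delta_Z=\Delta+\partial_z^2-\lambda\partial_z$. We write $c(s)$ for the constant in \eqref{eq:revP} on $Z$, so that $c(s)/s\to1$ as $s\to0$.

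For $V\in L^2(Z;Y)$, let $\nu_\zeta$ be the image under $V$ of the probability measure $\pp_s(\zeta,\cdot)\m_Z$. We define the smoothing operator and the discrete energy by
\[
 R_sV(\zeta):=\bary\nu_\zeta,\qquad\mathcal E_s(V):=\iint\rho^2(V(\zeta),V(\zeta'))\,\pp_s(\zeta,\zeta').
\]
The functional $\mathcal E_s$ is continuous on $L^2(Z;Y)$, and (M3) gives
\begin{equation}\label{eq:contr}
 \rho(R_sV,R_sW)\le\PP_s\,\rho(V,W).
\end{equation}
The discrete problem reads: find $U_s\in L^2(Z;Y)$ such that
\begin{equation}\label{eq:discrete}
 U_s=R_sU_s\quad\text{in }Q,\qquad U_s=\bar u\quad\text{in }Z\setminus Q .
\end{equation}

\begin{theorem}[Well-posedness of the discrete problem]\label{thm:disc}
For every $s>0$, problem \eqref{eq:discrete} has a unique solution, and $\mathcal E_s(U_s)\le\mathcal E_s(U)$.
\end{theorem}
\begin{proof}
For $V$ equal to $\bar u$ outside $Q$, let $V^+$ equal $R_sV$ in $Q$ and $\bar u$ elsewhere. By \eqref{eq:gap}, the norm of $\PP_s$ on $L^2(Z)$ is at most $e^{-\lambda^2s/4}$. So $V\mapsto V^+$ is a strict contraction by \eqref{eq:contr}, and it has a unique fixed point.

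Apply the quadrilateral inequality of (M2) to $V^+(\zeta),V(\zeta),V^+(\zeta'),V(\zeta')$, in this order, and integrate against $\pp_s$. This gives
\[
 \mathcal E_s(V^+)+\mathcal E_s(V)\le2\int\Big(\int\rho^2(V^+(\zeta),\cdot)\ud\nu_\zeta+\rho^2(V^+(\zeta),V(\zeta))\Big)\ud\m_Z(\zeta)\le2\mathcal E_s(V).
\]
The last step is \eqref{eq:var} with $q=V(\zeta)$ for $\zeta\in Q$, and is an equality for $\zeta\notin Q$. Thus the iteration does not increase $\mathcal E_s$. Starting it from $U$ proves the claim.
\end{proof}

We need two estimates for $R_s$. The first contains the curvature constant of $X$, and not the much worse constant of $Z$.

\begin{lemma}[Gradient estimate]\label{lem:grad}
Let $V\in L^2(Z;Y)$ and $W\in W^{1,2}(Z;Y)$, and put $\mathcal R=\big(\PP_s\rho^2(V,W)/2c(s)\big)^{1/2}$. Then $R_sV\in W^{1,2}(Z;Y)$, and
\[
 |\nabla R_sV|\le e^{-Ks}\,\PP_s|\nabla W|+\sqrt n\,\mathcal R,\qquad|\partial_zR_sV|\le\PP_s|\partial_zW|+\mathcal R .
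\]
\end{lemma}
\begin{proof}
We have $\PP_s=P_s\otimes T_s$, where $T_s$ is convolution in $z$ with a shifted Gaussian. Hence $\PP_s$ commutes with $\partial_z$, and the $X$-component of $d\PP_sf$ is given by \eqref{eq:kernel}, with $\pp_s$ in place of $p_s$.

For $\varphi\in\mathcal L$, write $\varphi\circ V=\varphi\circ W+f$, where $|f|\le\rho(V,W)$. By \eqref{eq:revP}, $|d\PP_sf|\le\mathcal R$. Therefore
\begin{equation}\label{eq:direction}
 |d\PP_s(\varphi\circ V)(e_i)|\le G_i+\mathcal R,\qquad G_i(\zeta):=\int\big|dW_{\zeta'}\big(L_s(x,x')e_i\big)\big|\,\pp_s(\zeta,\zeta')\ud\m_Z(\zeta'),
\end{equation}
where $\zeta=(x,z)$ and $\zeta'=(x',z')$. Likewise, $|\partial_z\PP_s(\varphi\circ V)|\le\PP_s|\partial_zW|+\mathcal R$.

Now $\PP_s(\varphi\circ V)(\zeta)=\int\varphi\ud\nu_\zeta$. By Kantorovich duality, countably many of the functionals $\nu\mapsto\int\varphi\ud\nu$ determine $W_1$ on measures carried by the separable range of $V$. Since the barycentre is $1$-Lipschitz, Lemma \ref{lem:comp} shows that $R_sV$ is Sobolev and satisfies the same bounds in each direction.

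Finally, $\operatorname{tr}(L^TAL)\le\|L\|_{\rm op}^2\operatorname{tr}A$ for every nonnegative symmetric matrix $A$. Together with Minkowski's inequality, this gives $(\sum_iG_i^2)^{1/2}\le e^{-Ks}\PP_s|\nabla W|$.
\end{proof}

The second estimate extends \eqref{eq:revP} to barycentres. It is essential that no dimensional factor is lost.

\begin{lemma}[Reverse Poincar\'e inequality]\label{lem:rev}
For every $V\in L^2(Z;Y)$,
\[
 2c(s)\int|dR_sV|^2+\int\rho^2(V,R_sV)\le\mathcal E_s(V).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:contr} and Lemma \ref{lem:lsc}, it suffices to treat simple maps. So let $V=q_j$ on $A_j$, where $A_0,\dots,A_k$ partition $Z$ into sets of positive measure, $q_0=o$, and $A_1,\dots,A_k$ have finite measure. Set
\[
 a_j=\PP_s\mathbf 1_{A_j}>0,\qquad B=R_sV,\qquad r_j=\rho(B,q_j),\qquad g_j=\tfrac12r_j^2 .
\]
Then $\nu_\zeta=\sum_ja_j(\zeta)\delta_{q_j}$. The map $B$ is bounded, and it is Sobolev by Lemma \ref{lem:grad} with $W=o$. The functions $a_j$ and $g_j$ belong to $W^{1,2}(Z)$ up to additive constants.

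Apply \eqref{eq:var} to $\nu_\zeta$ with $q=B(\zeta')$, and to $\nu_{\zeta'}$ with $q=B(\zeta)$. Adding the results gives
\[
 \rho^2(B(\zeta),B(\zeta'))\le-\sum_j\big(a_j(\zeta')-a_j(\zeta)\big)\big(g_j(\zeta')-g_j(\zeta)\big).
\]
Average over $\zeta'$ in a small ball about $\zeta$. We use (M1) on the left, and the polarised form of (M1) for real functions on the right. Let $v_j$ be the gradient of $a_j$ on $Z$. Since $|dg_j(v)|\le r_j|dB(v)|$, we obtain, almost everywhere,
\begin{equation}\label{eq:CS}
 |dB|^2\le-\sum_jdg_j(v_j)\le\Big(\sum_ja_jr_j^2\Big)^{\frac12}\Big(\sum_j\frac{|dB(v_j)|^2}{a_j}\Big)^{\frac12}.
\end{equation}

Next, apply \eqref{eq:revP} to $\sum_j(\alpha_j-\alpha_0)\mathbf 1_{A_j}$ with rational $\alpha_j$. By continuity in $\alpha$, at almost every point,
\[
 2c(s)\Big|\sum_j\alpha_jv_j\Big|^2\le\sum_j\alpha_j^2a_j\qquad\text{for all }\alpha\in\R^{k+1}.
\]
For a unit vector $e$, the choice $\alpha_j=\langle v_j,e\rangle/a_j$ yields $\sum_j\langle v_j,e\rangle^2/a_j\le1/2c(s)$. Use this for each vector of an orthonormal basis that diagonalises the quadratic form $|dB(\cdot)|^2$. It follows that
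\[
 \sum_j\frac{|dB(v_j)|^2}{a_j}\le\frac{|dB|^2}{2c(s)} .
\]
Inserting this into \eqref{eq:CS} gives $2c(s)|dB|^2(\zeta)\le\int\rho^2(B(\zeta),\cdot)\ud\nu_\zeta$. We conclude by applying \eqref{eq:var} with $q=V(\zeta)$ and integrating.
\end{proof}

\begin{theorem}[Convergence of the discretisation]\label{thm:conv}
Let $V_s=R_sU_s$. Then $V_s=U_s$ in $Q$. As $s\to0$, we have $\int\rho^2(U_s,V_s)=O(s)$, and
\[
 |\nabla V_s|\to|\nabla U|,\qquad|\partial_zV_s|\to|\partial_zU|\qquad\text{in }L^2(Z).
\]
\end{theorem}
\begin{proof}
Lemma \ref{lem:rev}, Theorem \ref{thm:disc} and Lemma \ref{lem:asym} in the appendix give
\[
 2c(s)\int|dV_s|^2+\int\rho^2(U_s,V_s)\le\mathcal E_s(U_s)\le\mathcal E_s(U)=2s\Big(\int|dU|^2+o(1)\Big).
\]
Hence $\int\rho^2(U_s,V_s)=O(s)$ and $\limsup\int|dV_s|^2\le\int|dU|^2$. Since $U_s=\bar u$ outside $Q$, condition \eqref{eq:adm} holds. Theorem \ref{thm:min} gives $V_s\to U$ in $L^2$, and Lemma \ref{lem:lsc} completes the proof.
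\end{proof}

\section{A priori estimates}\label{sec:apriori}
By a \emph{test function} on an open subset of $X\times\R$ we mean a nonnegative $\phi\in C_c^\infty(\R;D(\Delta))$ with compact support in that set. Here $D(\Delta)\subset L^2(X)$ carries the graph norm. We begin with the regularised problem.

\begin{theorem}[Bochner inequality for the minimiser]\label{thm:bochnerU}
Let $(g,\kappa)$ be either $(|\nabla U^\varepsilon|,K)$ or $(|\partial_tU^\varepsilon|,0)$. For every test function $\phi$ on $Q$,
\begin{equation}\label{eq:bochnerU}
 \iint g\,\big(\varepsilon\partial_t^2\phi+\partial_t\phi+\Delta\phi-\kappa\phi\big)\ud\m\ud t\ge0 .
\end{equation}
\end{theorem}
\begin{proof}
The function $\Phi=e^{\lambda z}\phi$ belongs to $D(\Delta_Z)$, and
\[
 \Delta_Z\Phi=e^{\lambda z}\big(\varepsilon\partial_t^2\phi+\partial_t\phi+\Delta\phi\big).
\]
Let $g_s=|\nabla V_s|$ in the first case, and $g_s=\lambda|\partial_zV_s|$ in the second. By Theorem \ref{thm:conv}, $g_s\to g$ in $L^2(Z)$. Lemma \ref{lem:grad}, with $V=U_s$ and $W=V_s$, gives
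\[
 g_s\le e^{-\kappa s}\,\PP_sg_s+Cs^{-\frac12}\big(\PP_sf_s\big)^{\frac12},\qquad f_s:=\rho^2(U_s,V_s),
\]
for small $s$, with $C$ independent of $s$.

The functions $f_s$ are bounded in $L^1(Z)$ and vanish on $Q$. The support $S$ of $\Phi$ is compact and has positive distance from $Z\setminus Q$. Hence, by \eqref{eq:gauss} and the Bishop--Gromov inequality, there is $c_0>0$ such that
\[
 \int_S\PP_sf_s\ud\m_Z=\int_{Z\setminus Q}f_s\,\PP_s\mathbf 1_S\ud\m_Z\le Ce^{-c_0/s}.
\]
Multiplying the inequality for $g_s$ by $\Phi/s$ and integrating, we obtain
\[
 \int_Zg_s\,\frac{e^{-\kappa s}\PP_s\Phi-\Phi}{s}\ud\m_Z\ge-o(1).
\]
The quotient converges to $\Delta_Z\Phi-\kappa\Phi$ in $L^2(Z)$, which proves \eqref{eq:bochnerU}.
\end{proof}

We can now prove the main result. For a point $(x_0,t_0)$, write $\mathcal C_r=B_r(x_0)\times(t_0-r^2,t_0)$ and $|\mathcal C_r|=r^2\m(B_r(x_0))$.

\begin{theorem}[Regularity and the Eells--Sampson inequality]\label{thm:main}
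Let $X$ be an $\RCD(K,N)$ space, let $Y$ be a complete $\CAT(0)$ space, and let $u$ be a weak solution on $\Omega\times I$. Then $u$ has a locally Lipschitz representative on $\Omega\times I$.

Moreover, let $(g,\kappa)$ be either $(|\nabla u|,K)$ or $(|\partial_tu|,0)$. Then $g\in L^\infty_\loc\cap L^2_\loc(I;W^{1,2}_\loc(\Omega))$, and
\begin{equation}\label{eq:main}
 (\Delta-\partial_t)g\ge\kappa g,\qquad\tfrac12(\Delta-\partial_t)g^2\ge|\nabla g|^2+\kappa g^2
\end{equation}
hold weakly, against nonnegative compactly supported Lipschitz functions. In particular, \eqref{eq:ES} holds. Whenever $r\le R$ and $\mathcal C_{2r}\Subset\Omega\times I$,
\begin{equation}\label{eq:mvi}
 \esssup_{\mathcal C_r}g\le\frac{C(N,K^-R^2)}{|\mathcal C_{2r}|}\iint_{\mathcal C_{2r}}g\ud\m\ud t .
\end{equation}
\end{theorem}

The proof requires a linear lemma on very weak subsolutions.

\begin{lemma}\label{lem:sub}
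Let $\kappa\in\{K,0\}$ and $0\le g\in L^2_\loc(\Omega\times I)$. Suppose that
\begin{equation}\label{eq:sub}
 \iint g\,(\partial_t\phi+\Delta\phi-\kappa\phi)\ud\m\ud t\ge0
\end{equation}
for all test functions on $\Omega\times I$. Then $g\in L^2_\loc(I;W^{1,2}_\loc(\Omega))$, and \eqref{eq:main} and \eqref{eq:mvi} hold.
\end{lemma}
\begin{proof}
We first prove \eqref{eq:mvi}. Let $\xi$ be the product of the cut-off in (R1) with a smooth function of time, which vanishes near $t_0-4r^2$, equals $1$ after $t_0-2r^2$, and has derivative $O(r^{-2})$. Let $t\in(t_0-r^2,t_0)$ be a Lebesgue point of $\tau\mapsto\xi g(\tau)\in L^2(X)$. For bounded $f\ge0$ supported in $B_r(x_0)$, set $F(\tau)=e^{-\kappa(t-\tau)}P_{t-\tau}f$. This function solves $(\partial_\tau+\Delta-\kappa)F=0$. Testing with $\xi F$, cut off just before time $t$, gives
\[
 \int g(t)f\ud\m\le\int_{t_0-4r^2}^t\int g\,\big((\partial_\tau\xi+\Delta\xi)F+2\langle\nabla\xi,\nabla F\rangle\big)\ud\m\ud\tau .
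\]
Where the derivatives of $\xi$ do not vanish, either $t-\tau\ge r^2$ or the distance from $B_r(x_0)$ is at least $r/2$. There, \eqref{eq:gauss} and the Bishop--Gromov inequality give
\[
 F+r|\nabla F|\le\frac{C\|f\|_{L^1}}{\m(B_{2r}(x_0))}.
\]
Since $f$ is arbitrary, \eqref{eq:mvi} follows.

Next, let $\xi$ be any product cut-off of this kind with compact support in $\Omega\times I$. Let $S_\sigma$ be the composition of $P_\sigma$ with an even, nonnegative mollifier in time of width $\sigma$. Put $h=S_\sigma(\xi g)$ and test with $\xi S_\sigma h$. Since $\iint h\,\partial_th=0$, we get
\[
 \iint\big(|\nabla h|^2+\kappa h^2\big)\le\iint g\,\big((\partial_t\xi+\Delta\xi)S_\sigma h+2\langle\nabla\xi,\nabla S_\sigma h\rangle\big)\le C(\xi,g)\big(1+\|\nabla h\|_{L^2}\big).
\]
Thus $\nabla h$ is bounded in $L^2$ as $\sigma\to0$, and $\xi g\in L^2(\R;W^{1,2}(X))$.

We may now integrate by parts in \eqref{eq:sub}. Approximating $\phi$ by $\xi S_\sigma\phi$, with $\xi=1$ on its support, extends the resulting inequality to all nonnegative compactly supported $\phi$ with $\phi,\partial_t\phi,\nabla\phi\in L^2$. This gives the first inequality in \eqref{eq:main}. For the second, let $g_\sigma$ be the mollification of $g$ in time. It satisfies the first inequality, which we test with $\phi g_\sigma$ before letting $\sigma\to0$.
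\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a test function $\phi$ on $\Omega\times I$, choose a cylinder $Q$ as in Section \ref{sec:reg} containing its support. By Theorem \ref{thm:error}, we may let $\varepsilon\to0$ in \eqref{eq:bochnerU}. This yields \eqref{eq:sub} for both pairs $(g,\kappa)$, so Lemma \ref{lem:sub} gives \eqref{eq:main} and \eqref{eq:mvi}.

In particular, $|\nabla u|$ and $|\partial_tu|$ are locally bounded. Let $(q_j)$ be dense in the range of $u$. By (R1) on $X\times\R$, the functions $\rho(q_j,u)$ are locally Lipschitz outside a common null set, uniformly in $j$. Since $\rho(p,p')=\sup_j|\rho(q_j,p)-\rho(q_j,p')|$ on that range and $Y$ is complete, $u$ has a locally Lipschitz representative.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also holds when $g$ is the operator norm of the spatial differential and $\kappa=K$. Indeed, \eqref{eq:direction} holds for every unit spatial direction, which gives Lemma \ref{lem:grad} for that norm. Lemma \ref{lem:lsc} holds for every frame, so by polarisation the quadratic forms converge in $L^1$ in Theorems \ref{thm:error} and \ref{thm:conv}. The rest of the proof is unchanged. For harmonic maps, this recovers the operator norm inequality of \cite{Gig23,MS}.
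\end{remark}

\section{Applications}\label{sec:appl}
Applying Theorem \ref{thm:main} to a time-independent solution answers the second question of the introduction.

\begin{corollary}[Bochner inequality for the energy density]
Let $u\in W^{1,2}_\loc(\Omega;Y)$ be locally energy minimising. Then $u$ is locally Lipschitz, $|\nabla u|\in W^{1,2}_\loc\cap L^\infty_\loc$, and, weakly in $\Omega$,
\[
 \Delta|\nabla u|\ge K|\nabla u|,\qquad\tfrac12\Delta|\nabla u|^2\ge\big|\nabla|\nabla u|\big|^2+K|\nabla u|^2 .
\]
\end{corollary}

The constant $K$ cannot be improved, as harmonic functions on space forms already show. Since Theorem \ref{thm:main} is local, it also applies to targets that are only locally $\CAT(0)$.

\begin{corollary}[Eells--Sampson theorem]
Let $X$ be a compact $\RCD(K,N)$ space, let $Y_0$ be a compact locally $\CAT(0)$ length space, and let $f:X\to Y_0$ be Lipschitz. There is a continuous map $u:X\times[0,\infty)\to Y_0$ with $u(0)=f$, locally Lipschitz for $t>0$, whose local lifts to the universal cover of $Y_0$ are weak solutions. It satisfies
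\begin{equation}\label{eq:BE}
 |\nabla u(t)|\le e^{-K(t-\tau)}P_{t-\tau}|\nabla u(\tau)|\qquad\text{for all }0\le\tau<t .
\end{equation}
As $t\to\infty$, $u(t)$ converges uniformly to a Lipschitz map that minimises the energy in the homotopy class of $f$.
\end{corollary}
\begin{proof}
Let $Y$ be the universal cover of $Y_0$, which is $\CAT(0)$. Consider the bundle over $X$ whose fibre at $x$ consists of the homotopy classes of paths starting at $f(x)$. Over a small ball, its sections are maps into $Y$, defined up to a deck transformation. The continuous sections project onto exactly the maps homotopic to $f$.

The $L^2$ sections form a complete $\CAT(0)$ space. On this space the energy is convex and lower semicontinuous, because \eqref{eq:convex} and the proof of Lemma \ref{lem:lsc} are local. Let $u$ be the gradient flow of the energy, starting from the section of constant paths. By \cite{Mayer,AGS08}, the flow is contractive, and $E(u(t))$ decreases to $\inf E$.

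As in Remark \ref{rem:examples}, $u$ is a weak solution over each small ball. By Theorem \ref{thm:main} and a Lipschitz partition of unity, $g=|\nabla u|$ satisfies $(\Delta-\partial_t)g\ge Kg$ on $X\times(0,\infty)$. Testing with the backward heat flow gives \eqref{eq:BE} for almost all $\tau<t$. Since the energy is nonincreasing, Lemma \ref{lem:lsc} shows that $t\mapsto g(t)$ is right-continuous in $L^2$. So \eqref{eq:BE} holds for all $0\le\tau<t$.

Use \eqref{eq:BE} with $\tau=0$ for $t\le1$, and with $\tau=t-1$ and \eqref{eq:gauss} for $t\ge1$. This shows that the maps $u(t)$ are uniformly Lipschitz. Their continuity in $L^2$ therefore implies that $u$ is continuous up to $t=0$.

By the Arzel\`a--Ascoli theorem, the projections of $u(t_k)$ converge uniformly to a Lipschitz map $f_\infty$ along some sequence $t_k\to\infty$. For large $k$, $f_\infty$ lifts to a section $v_k$ with $\sup_X\rho(v_k,u(t_k))\to0$. By lower semicontinuity, $E(v_k)=E(f_\infty)=\inf E$, so $v_k$ is stationary under the flow. Hence $D(u(t),v_k)\le D(u(t_k),v_k)$ for $t\ge t_k$. It follows that the projection of $u(t)$ converges to $f_\infty$ in $L^2$, and then uniformly.
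\end{proof}

\section{Conclusions}\label{sec:concl}
We have shown that the harmonic map heat flow from an $\RCD(K,N)$ space into a $\CAT(0)$ space is locally Lipschitz and satisfies the Eells--Sampson inequality for its energy density.

De Giorgi's functional enters in two ways. It replaces the flow by a minimiser, which allows the discrete solutions to be identified through their energy alone. Its exponential weight also supplies the spectral gap that makes the continuous and discrete problems well-posed. Although the curvature bound of the weighted cylinder degenerates as $\varepsilon\to0$, the product structure keeps the constant $K$ in the estimate for the spatial derivatives.

The results are interior, and \eqref{eq:ES} contains the Kato term rather than a full Hessian. Regularity up to a lateral boundary, the case $N=\infty$, and targets with a positive upper curvature bound are not covered here.

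\appendix
\section{Short-time asymptotics of the discrete energy}\label{app}
We prove the consistency statement used in Theorem \ref{thm:conv}. A pointwise version appears in \cite{MS}.

\begin{lemma}\label{lem:asym}
Let $M$ be an $\RCD(K,N)$ space with frame $e_1,\dots,e_n$, and let $V\in W^{1,2}(M;Y)$. Then
\[
 \lim_{s\to0}\frac1s\iint\rho^2(V(x),V(y))\,p_s(x,y)\ud\m(y)\ud\m(x)=2\int|dV|^2\ud\m .
\]
\end{lemma}
\begin{proof}
Write $k_r=k_r[V]$. We have $\int k_r\ud\m\le Ce^{Cr}$ for all $r>0$, with $C$ depending on $M$ and $V$. For small $r$ this follows from (M1). For the remaining $r$ it follows from $\rho(V,o)\in L^2$ and the Bishop--Gromov inequality.

Fix an integer $\ell$, and let $s\le1$. Split the region $\dist(x,y)\ge\ell\sqrt s$ into shells of width $\sqrt s$. By \eqref{eq:gauss}, its contribution is at most
\[
 C\sum_{j\ge\ell}(j+1)^2e^{-j^2/5+Cj}\int k_{(j+1)\sqrt s}\ud\m ,
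\]
which tends to zero as $\ell\to\infty$, uniformly in $s$.

Let $J_s(x)=s^{-1}\int_{B_{\ell\sqrt s}(x)}\rho^2(V(x),V(y))\,p_s(x,y)\ud\m(y)$ be the remaining part. At almost every $x$ the tangent cone is $\R^n$. Heat kernels converge under measured Gromov--Hausdorff convergence \cite{AHT}. Hence, with $\omega_n$ the volume of the Euclidean unit ball,
\[
 \m(B_{\sqrt s}(x))\,p_s(x,y)-\omega_n(4\pi)^{-\frac n2}e^{-\dist^2(x,y)/4s}\to0\quad\text{uniformly for }y\in B_{\ell\sqrt s}(x).
\]
Also $\m(B_{a\sqrt s}(x))/\m(B_{\sqrt s}(x))\to a^n$ for each $a>0$, so that, by (M1),
\[
 \frac1{s\,\m(B_{\sqrt s}(x))}\int_{B_{a\sqrt s}(x)}\rho^2(V(x),V(y))\ud\m(y)\to\frac{a^{n+2}}{n+2}\,|dV|^2(x).
\]
It follows that, almost everywhere,
\[
 J_s(x)\to|dV|^2(x)\,\omega_n(4\pi)^{-\frac n2}\int_0^\ell a^{n+1}e^{-a^2/4}\ud a .
\]
By \eqref{eq:gauss}, $J_s\le C_\ell\,k_{\ell\sqrt s}$, and the right-hand side converges in $L^1$ by (M1). So $J_s$ converges in $L^1$ as well. The factor multiplying $|dV|^2$ tends to $2$ as $\ell\to\infty$, which completes the proof.
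\end{proof}

\end{document}
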